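\documentclass[12pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\DeclareMathOperator{\gd}{gd}
\DeclareMathOperator{\artanh}{artanh}
\DeclareMathOperator{\arcosh}{arcosh}
\DeclareMathOperator{\arsinh}{arsinh}
\DeclareMathOperator{\conv}{conv}
\newcommand{\Chat}{\widehat{\mathbb C}}

\title{The classical retrosection theorem in genus two and three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that every closed Riemann surface of genus two or three is uniformized by a classical Schottky group. This settles the first two cases of the classical Schottky uniformization conjecture. In arbitrary genus, we show that a closed surface has such a uniformization if it can be cut into a planar surface along disjoint geodesics of length at most $5.8$. We also obtain a conformal uniformization by a classical Schottky group for every infinite genus surface with no planar ends that has a pants decomposition with cuffs of length at most $3$.
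\end{abstract}

\maketitle

\section{Introduction and statement of results}\label{sec:intro}

This paper concerns the question of which Riemann surfaces are uniformized conformally by a classical Schottky group. Basmajian and Matsuzaki \cite{BM} show that an infinite genus surface with no planar ends and a bounded pants decomposition has such a uniformization after a quasiconformal deformation. For closed surfaces the quasiconformal statement is automatic, while the conformal one is a long-standing problem. We solve that problem in genus two and three. We begin by fixing some terms.

Let $C_1,C_1',\dots,C_g,C_g'$ bound $2g$ disjoint closed Jordan domains in $\Chat$, and suppose that for each $i$ a M\"obius transformation maps the exterior of $C_i$ onto the interior of $C_i'$. These transformations generate a \emph{Schottky group} $G$. We write $\Omega(G)$ for its region of discontinuity.

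\begin{definition}
The group $G$ is \emph{classical} if, for some choice of generators, the curves can be taken to be circles. A Riemann surface is \emph{uniformized} by $G$ if it is conformally equivalent to $\Omega(G)/G$. A \emph{cut system} on a closed hyperbolic surface of genus $g$ is a set of $g$ disjoint simple closed geodesics with connected complement.
\end{definition}

Koebe's retrosection theorem \cite{Ko} says that every closed Riemann surface is uniformized by a Schottky group. In each rank $g\ge2$ there are non-classical Schottky groups (Marden \cite{Ma}), but a given surface has many uniformizations. The \emph{classical Schottky uniformization conjecture}, usually attributed to Bers, asserts that one of them is classical; see \cite{Hi}. In three-dimensional terms, the surface should bound a hyperbolic handlebody that is cut into a convex polyhedron by $g$ disjoint totally geodesic discs. Our main result is the following.

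\vskip10pt
\noindent{\bf Theorem A} (Theorem \ref{thm:main}){\bf .}
{\it Every closed Riemann surface of genus two or three is uniformized by a classical Schottky group.}
\vskip10pt

The analogous statement for Riemann surfaces with nodes is false in genus three, by an example of Hidalgo and Maskit \cite{HM}. We deduce Theorem A from a criterion that holds in every genus.

\vskip10pt
\noindent{\bf Theorem B} (Theorem \ref{thm:criterion}){\bf .}
{\it Let $R$ be a closed Riemann surface of genus $g\ge2$. Suppose $R$ has a cut system in which either all curves have length at most $5.8$, or one curve has length at most $6.8$ and the others have length at most $5.05$. Then $R$ is uniformized by a classical Schottky group.}
\vskip10pt

The same analytic tool removes the quasiconformal deformation from \cite[Theorem B]{BM} when the cuffs are short enough.

\vskip10pt
\noindent{\bf Theorem C} (Theorem \ref{thm:infinite}){\bf .}
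{\it Let $R$ be a Riemann surface of infinite genus with no planar ends. If $R$ has a pants decomposition with cuffs of length at most $3$, then $R$ is uniformized by an infinitely generated classical Schottky group.}
\vskip10pt

The conjecture was known for surfaces having an anticonformal involution with fixed points (Koebe), and for surfaces with a sufficiently short cut system (McMullen); see the account in \cite{Hi}. The second case rests on the fact that a ring domain of large modulus contains an essential circle, a subject studied by Herron, Liu and Minda \cite{HLM}.

The work closest to ours is a preprint of Williams \cite{Wi}. It looks for circles in lifted collars, and it claims both the genus two case and a criterion with length bound $2\pi^2/\log 32\approx5.696$. However, the inequality of Maskit used there bounds the modulus of a collar from above, whereas the argument needs a bound from below, so neither claim is established there. Both follow from Theorems A and B.

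Hou \cite{Ho2} has announced the conjecture in all genera, as a consequence of the preprint \cite{Ho1}. To our knowledge that preprint is unpublished, and the problem is still stated as a conjecture in \cite{Hi}, which argues that it holds on an open dense set. We use nothing from \cite{Hi,Ho1,Ho2,Wi}. Our results leave the conjecture undecided in genus four and higher.

Disjoint collars about a cut system are too thin for a direct modulus argument at the lengths we need. We therefore use two collars about each curve. If no curve of the system can be exchanged for a shorter one, then each lifted curve has a wide embedded collar in $\Omega(G)$, although these wide collars may overlap one another. A distortion theorem shows that univalence on the wide collar forces a circle to lie in a much narrower one. The narrow collars are disjoint.

\vskip10pt
\noindent{\bf Plan of the paper:} Section \ref{sec:basics} collects standard facts. In section \ref{sec:rings} we prove the distortion theorem, and in section \ref{sec:reduced} we construct the two families of collars. These are combined in section \ref{sec:criterion} to give Theorem B. In section \ref{sec:low} we find short cut systems in genus two and three and prove Theorem A. Section \ref{sec:infinite} treats infinite genus.

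\section{Definitions and basics}\label{sec:basics}

Surfaces are oriented, and hyperbolic metrics have curvature $-1$. For $h>0$ put
\[
A(h)=\{z: e^{-h}<|z|<e^{h}\},
\]
and let $\gd t=\arctan(\sinh t)$. A Jordan curve in a ring domain is \emph{essential} if it separates the two boundary components.

Let $\gamma$ be a simple closed geodesic of length $\ell$. We say that $\gamma$ has a \emph{collar of width $w$} if Fermi coordinates $(s,t)$ with $|t|<w$ embed an annulus about $\gamma$. The function $\exp\big(\frac{2\pi}{\ell}(\gd t+is)\big)$ is then a conformal coordinate, in which
\begin{equation}\label{eq:collar}
\text{the collar of width $w'\le w$ is the annulus } A\big(2\pi\gd(w')/\ell\big).
\end{equation}
By the collar lemma, disjoint simple closed geodesics have disjoint \emph{standard} collars, of width $\arsinh(1/\sinh(\ell/2))$. For this lemma and the trigonometry of right-angled pentagons and hexagons we refer to Buser \cite{Bu}.

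We use the retrosection theorem in the following form \cite{Ko,Be}. For each cut system $\gamma_1,\dots,\gamma_g$ on $R$ there are a Schottky group $G$ and a holomorphic covering $\Omega(G)\to R$, with deck group $G$, under which every $\gamma_i$ lifts to Jordan curves. These lifts divide $\Omega(G)$ into the translates of a fundamental domain bounded by $2g$ curves paired by generators of $G$. The translates are adjacent in the pattern of a tree. We call $G$ the Schottky group of the cut system, and we give $\Omega(G)$ the lifted hyperbolic metric.

\begin{lem}\label{lem:classical}
Let $N_1,\dots,N_g$ be disjoint collars about the curves of a cut system, with Schottky group $G$. If for each $i$ some lift of $N_i$ to $\Omega(G)$ contains an essential circle, then $G$ is classical.
\end{lem}

\begin{proof}
Each lift of $N_i$ projects homeomorphically onto $N_i$, so the circle projects to a simple closed curve $c_i$ that is essential in $N_i$. An isotopy of $R$ supported in $\bigcup N_i$ takes each $\gamma_i$ to $c_i$. Its lift is $G$-equivariant. It carries the fundamental domain to a domain bounded by $2g$ translates of the circles, and these are paired by the same generators.
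\end{proof}

\section{Circles in ring domains}\label{sec:rings}

For $0<\eta<h$ set
\[
\rho=e^{-2\eta},\qquad x=e^{-2h},\qquad a=\sqrt{\artanh(x/\rho)},\qquad b=\sqrt{\artanh(x\rho)},
\]
and define
\[
\Theta(h,\eta)=\arctan\rho+\frac{2ab+x(a^2+b^2)}{1-x^2}.
\]

\begin{thm}\label{thm:ring}
If $\Theta(h,\eta)<\pi/4$, then for every conformal embedding $f:A(h)\to\Chat$ the ring domain $f(A(\eta))$ contains an essential circle.
\end{thm}

We first identify the obstruction to finding a circle. Call the pairs $p_1,p_2$ and $q_1,q_2$ \emph{linked} if the four points are distinct and lie on a circle in the cyclic order $p_1,q_1,p_2,q_2$.

\begin{lem}\label{lem:linked}
Let $K_0$ and $K_1$ be disjoint closed Jordan domains in $\Chat$. If no pair of points of $K_0$ is linked with a pair of points of $K_1$, then some circle disjoint from $K_0\cup K_1$ separates them.
\end{lem}

\begin{proof}
Regard $\Chat$ as the unit sphere in $\mathbb R^3$. It suffices to show that the convex hulls $\conv K_0$ and $\conv K_1$ are disjoint, since a plane then separates them strictly.

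Suppose the hulls meet. For $0\le t\le1$, let $K^t$ be the image of $\{|z|\le t\}$ under a homeomorphism of the closed unit disc onto $K_0$. Let $t$ be the least value for which $\conv K^t$ meets $\conv K_1$. The single point $K^0$ is not in $\conv K_1$, so $t>0$. For $s<t$ there is a plane separating $K^s$ from $K_1$. A limit of such planes is a plane $\Pi$ having $K^t$ and $K_1$ in opposite closed half-spaces.

A common point of the two hulls lies in $\Pi$, and hence in both $\conv(K^t\cap\Pi)$ and $\conv(K_1\cap\Pi)$. Thus $K^t\cap\Pi$ and $K_1\cap\Pi$ are disjoint non-empty compact subsets of a circle. They contain no linked pairs, so the second set lies in a single complementary arc of the first. A chord then separates them, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ring}]
The complement of $f(A(\eta))$ consists of closed Jordan domains $K_0$ and $K_1$, bounded by the images of $|z|=e^{-\eta}$ and $|z|=e^{\eta}$ respectively. We may assume that neither contains $\infty$. Consider the cross ratio
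\[
X=\frac{(q_1-p_1)(q_2-p_2)}{(q_1-p_2)(q_2-p_1)},\qquad p_1,p_2\in K_0,\quad q_1,q_2\in K_1 .
\]
It is continuous and non-zero on the simply connected space $K_0^2\times K_1^2$. It equals $1$ on the connected subset where $p_1=p_2$ or $q_1=q_2$. Let $\Phi$ be the continuous branch of $\arg X$ that vanishes on this subset. Linked pairs have $X<0$, so by Lemma \ref{lem:linked} it is enough to prove that
\begin{equation}\label{eq:goal}
|\Phi|\le4\,\Theta(h,\eta).
\end{equation}
Since $\Phi$ is harmonic in each variable, we may assume that $p_j=f(z_j)$ and $q_j=f(\zeta_j)$, where $|z_j|=e^{-\eta}$, $|\zeta_j|=e^{\eta}$ and $z_1\ne z_2$.

Put $M(p)=(p-p_1)/(p-p_2)$ and $m(z)=(z-z_1)/(z-z_2)$. The quotient $(M\circ f)/m$ is holomorphic and has no zeros in $A(h)$. Both $M\circ f$ and $m$ have winding number zero on a circle $|z|=r<e^{-\eta}$, because that circle and its image bound discs free of zeros and poles of $m$ and $M$ respectively. Hence
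\[
M\circ f=m\,e^{H},\qquad H(z)=\sum_{n\in\mathbb Z}c_nz^n\quad (z\in A(h)).
\]
With a continuous branch of $\arg m$ on $|z|\ge e^\eta$, we have
\begin{equation}\label{eq:split}
\Phi=\arg m(\zeta_1)-\arg m(\zeta_2)+\operatorname{Im}\big(H(\zeta_1)-H(\zeta_2)\big).
\end{equation}

We first treat the terms involving $m$. Let $v_j=e^{-\eta}z_j$, so that $|v_j|=\rho$. The image of $\{|z|\ge e^\eta\}$ under $m$ is the disc with center $(1-v_1\bar v_2)/(1-\rho^2)$ and radius $|v_1-v_2|/(1-\rho^2)$. It subtends at the origin the angle
\begin{equation}\label{eq:angle}
2\arcsin\frac{|v_1-v_2|}{|1-v_1\bar v_2|}\le2\arcsin\frac{2\rho}{1+\rho^2}=4\arctan\rho .
\end{equation}

To estimate $H$ we use the area method, as in the proof of the Grunsky inequalities. Up to additive constants,
\[
\log m=\sum_{n\ge1}\alpha_nz^n\quad(|z|<e^{-\eta}),\qquad
\log m=\sum_{n\ge1}\beta_nz^{-n}\quad(|z|>e^{-\eta}),
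\]
where $\alpha_n=(z_2^{-n}-z_1^{-n})/n$ and $\beta_n=(z_2^n-z_1^n)/n$. Let $u_n$ denote the Laurent coefficients of $\log m+H$ on the circle $|z|=r$.

If $e^{-h}<r<e^{-\eta}$, the image of this circle bounds a Jordan domain in the interior of $K_0$, on which $\log M$ is holomorphic. By Green's formula, the integral of $|(\log M)'|^2$ over that domain is $\pi\sum_{n\in\mathbb Z}n|u_n|^2r^{2n}$, so this sum is non-negative. If $e^\eta<r<e^h$, the same argument in $K_1$ shows that the sum is non-positive. Letting $r\to e^{-h}$ and $r\to e^{h}$ gives
\begin{align*}
N_-^2:=\sum_{n\ge1}n|c_{-n}|^2x^{-n}&\le\sum_{n\ge1}n|\alpha_n+c_n|^2x^n,\\
N_+^2:=\sum_{n\ge1}n|c_{n}|^2x^{-n}&\le\sum_{n\ge1}n|\beta_n+c_{-n}|^2x^n .
\end{align*}
The right sides are finite. For $0<t<1$ and real $\varphi$,
\begin{equation}\label{eq:series}
\sum_{n\ge1}\frac{t^n}{n}|1-e^{in\varphi}|^2=2\log\frac{|1-te^{i\varphi}|}{1-t}\le4\artanh t .
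\end{equation}
Therefore $\sum n|\alpha_n|^2x^n\le4a^2$ and $\sum n|\beta_n|^2x^n\le4b^2$. Since $x^n\le x^2x^{-n}$ for $n\ge1$, the triangle inequality yields $N_-\le2a+xN_+$ and $N_+\le2b+xN_-$. Consequently
\[
N_+\le\frac{2(b+xa)}{1-x^2},\qquad N_-\le\frac{2(a+xb)}{1-x^2}.
\]
Now apply the Cauchy--Schwarz inequality and \eqref{eq:series} to the positive and negative powers in $H(\zeta_1)-H(\zeta_2)$. We obtain
\[
|H(\zeta_1)-H(\zeta_2)|\le2aN_++2bN_-\le4\,\frac{2ab+x(a^2+b^2)}{1-x^2}.
\]
Together with \eqref{eq:split} and \eqref{eq:angle}, this proves \eqref{eq:goal}.
\end{proof}

\begin{cor}\label{cor:table}
The conclusion of Theorem \ref{thm:ring} holds for each pair $(h,\eta)$ in the following table.
\[
\begin{array}{cc|cccc|c}
h&\eta&\rho&x&a^2&b^2&\Theta(h,\eta)\\ \hline
1.134&0.262&0.5921&0.1035&0.1766&0.0614&0.7700\\
1.302&0.167&0.7161&0.0740&0.1037&0.0530&0.7822\\
0.967&0.402&0.4475&0.1446&0.3350&0.0648&0.7808\\
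0.910&0.600&0.3012&0.1620&0.6013&0.0488&0.7527
\end{array}
\]
\end{cor}

\begin{proof}
The last five columns are rounded to four places, and $\pi/4>0.785$.
\end{proof}

\section{Reduced cut systems}\label{sec:reduced}

Let $\gamma_1,\dots,\gamma_g$ be a cut system on a closed surface $R$ of genus $g\ge2$, with lengths $\ell_1,\dots,\ell_g$. Cutting $R$ along all the curves except $\gamma_i$ gives a surface $T_i$ of genus one. If we replace $\gamma_i$ by any non-separating simple closed geodesic of $T_i$, we obtain another cut system.

\begin{definition}
The cut system is \emph{reduced} if, for each $i$, the curve $\gamma_i$ is a shortest non-separating simple closed geodesic of $T_i$.
\end{definition}

Only finitely many closed geodesics have length below a given bound. Hence finitely many replacements turn any cut system into a reduced one without increasing any $\ell_i$.

Let $P$ be the compact planar surface obtained by cutting $R$ along the whole system, and let $\gamma_i^+,\gamma_i^-$ be the boundary components of $P$ coming from $\gamma_i$. An interior simple closed geodesic of $P$ that separates $\gamma_i^+$ from $\gamma_i^-$ is non-separating in $T_i$. In a reduced system it therefore has length at least $\ell_i$.

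\begin{lem}\label{lem:arcs}
For a reduced cut system the following hold.
\begin{enumerate}
\item Every essential arc in $P$ with both endpoints on the same boundary component has length greater than $2\arcosh2$.
\item For $i\ne j$, the distance $d$ in $P$ from either of $\gamma_i^\pm$ to either of $\gamma_j^\pm$ satisfies
\[
\cosh d\ge\coth(\ell_i/4)\coth(\ell_j/2).
\]
\item The distance in $P$ from $\gamma_i^+$ to $\gamma_i^-$ is at least $1$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Say the boundary component is $\gamma_i^+$. A shortest such arc is a simple orthogeodesic; let $2w$ be its length. Together with $\gamma_i^+$ it spans a geodesic pair of pants in $P$, with two other boundary curves $\alpha$ and $\beta$. One of these, say $\alpha$, either equals $\gamma_i^-$ or separates $\gamma_i^-$ from $\gamma_i^+$. In both cases $\ell(\alpha)\ge\ell_i$.

The arc divides each hexagon of the pair of pants into two right-angled pentagons. So there are $s,t>0$ with $s+t=\ell_i/2$ and
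\[
\sinh s\,\sinh w=\cosh(\ell(\alpha)/2),\qquad\sinh t\,\sinh w=\cosh(\ell(\beta)/2).
\]
Write $c=\cosh(\ell_i/2)$. Then $\cosh s>\sinh s\ge c/\sinh w$. Also $\sinh t\ge1/\sinh w$, and hence $\cosh t\ge\cosh w/\sinh w$. It follows that
\[
c=\cosh(s+t)>\frac{c\,(\cosh w+1)}{\sinh^2w}=\frac{c}{\cosh w-1},
\]
which gives $\cosh w>2$.

(2) A shortest arc between the two components spans, together with them, a geodesic pair of pants. Its third boundary curve $\alpha$ lies in the interior of $P$ and separates $\gamma_j^+$ from $\gamma_j^-$. Thus $\ell(\alpha)\ge\ell_j$. By the hexagon formula,
\[
\cosh d=\frac{\cosh\frac{\ell(\alpha)}2+\cosh\frac{\ell_i}2\cosh\frac{\ell_j}2}{\sinh\frac{\ell_i}2\sinh\frac{\ell_j}2}
\ge\frac{1+\cosh\frac{\ell_i}2}{\sinh\frac{\ell_i}2}\coth\frac{\ell_j}2=\coth\frac{\ell_i}4\coth\frac{\ell_j}2 .
\]

(3) Let $d$ be this distance. Close up a shortest arc by the shorter subarc of $\gamma_i$ between its endpoints. The result is a simple closed curve in $T_i$ of length at most $d+\ell_i/2$. It has intersection number one with $\gamma_i$, so it is non-separating. Hence $d\ge\ell_i/2$, which suffices when $\ell_i\ge2$. When $\ell_i<2$, the collar lemma gives $d\ge2\arsinh(1/\sinh1)>1$.
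\end{proof}

The width of the next collar does not depend on the length of the curve.

\begin{prop}\label{prop:wide}
Let $G$ be the Schottky group of a reduced cut system. Every lift $\tilde\gamma$ of $\gamma_i$ has a collar of width $\arcosh2$ in $\Omega(G)$. In the coordinate \eqref{eq:collar}, this collar is $A\big(2\pi^2/(3\ell_i)\big)$.
\end{prop}

\begin{proof}
We must show that distinct lifts of $\tilde\gamma$ to the universal cover are at distance at least $2\arcosh2$. Their common perpendicular projects to a geodesic arc $\sigma$ in $\Omega(G)$ that meets $\tilde\gamma$ orthogonally at both ends.

List in order the lifts of cut curves that $\sigma$ meets. The list begins and ends with $\tilde\gamma$. The copies of $P$ in $\Omega(G)$ are arranged in a tree, so two consecutive entries of the list must coincide. The corresponding subarc of $\sigma$ lies in one copy of $P$ and has both endpoints on the same boundary component. It is a geodesic transverse to the boundary, and is therefore essential. By Lemma \ref{lem:arcs}(1), its length exceeds $2\arcosh2$.

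The last assertion holds because $\gd(\arcosh2)=\pi/3$.
\end{proof}

\section{Classical Schottky uniformization I: A length criterion}\label{sec:criterion}

We now combine the results of the last two sections.

\begin{thm}\label{thm:criterion}
Let $R$ be a closed Riemann surface of genus $g\ge2$ with a cut system whose lengths satisfy one of the following conditions:
\begin{enumerate}
\item[(a)] $\ell_i\le5.8$ for all $i$;
\item[(b)] $\ell_i\le5.05$ for $i<g$, and $\ell_g\le6.8$.
\end{enumerate}
Then $R$ is uniformized by a classical Schottky group.
\end{thm}

\begin{proof}
We may assume that the cut system is reduced. Let $G$ be its Schottky group. Let $L_i\in\{5.8,\,5.05,\,6.8\}$ be the assumed bound on $\ell_i$, and assign to $\gamma_i$ the width $w_i$ given in the following table.
\[
\begin{array}{cc|cc}
L_i&w_i&2\pi^2/(3L_i)&2\pi\gd(w_i)/L_i\\ \hline
5.8&0.245&>1.134&>0.262\\
5.05&0.135&>1.302&>0.167\\
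6.8&0.45&>0.967&>0.402
\end{array}
\]

We first check that the $\gamma_i$ have disjoint collars $N_i$ of width $w_i$ in $R$. Since $2w_i<1$, parts (1) and (3) of Lemma \ref{lem:arcs} show that no collar overlaps itself. For $i<j$, let $d$ be the distance in $P$ from one of $\gamma_i^\pm$ to one of $\gamma_j^\pm$. In case (a), part (2) of the lemma gives
\[
\cosh d\ge\coth(1.45)\coth(2.9)>1.123>\cosh(0.49).
\]
In case (b) it gives
\[
\cosh d\ge\coth(1.2625)\coth(3.4)>1.1766>\cosh(0.585).
\]
In both cases $d>w_i+w_j$, as required.

Fix $i$ and a lift $\tilde\gamma$ of $\gamma_i$. By Proposition \ref{prop:wide} there is a conformal embedding
\[
f:A\big(2\pi^2/(3\ell_i)\big)\to\Omega(G)
\]
that maps $A(2\pi\gd(w_i)/\ell_i)$ onto the lift of $N_i$ about $\tilde\gamma$. Let $h$ and $\eta$ be the last two numbers in the row of the table for $L_i$. Since $\ell_i\le L_i$, the map $f$ is defined on $A(h)$, and $f(A(\eta))$ lies in the lift of $N_i$. By Corollary \ref{cor:table}, the ring domain $f(A(\eta))$ contains an essential circle, which is then also essential in the lift of $N_i$. Lemma \ref{lem:classical} shows that $G$ is classical.
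\end{proof}

\section{Classical Schottky uniformization II: Genus two and three}\label{sec:low}

\begin{thm}\label{thm:main}
Every closed Riemann surface of genus two or three has a cut system satisfying condition {\rm(b)} of Theorem \ref{thm:criterion}. Hence it is uniformized by a classical Schottky group.
\end{thm}

We choose the curves one at a time, so we need length bounds on surfaces with boundary. The next two lemmas provide them. They use two familiar devices from systolic geometry, namely capping with hemispheres and averaging over the unit tangent bundle.

\begin{lem}\label{lem:torus}
Let $T$ be a compact hyperbolic surface of genus one with geodesic boundary components of lengths $b_1,\dots,b_n$. Then $T$ has a non-separating simple closed geodesic whose length $\ell$ satisfies
\[
\ell^2\le\frac2{\sqrt3}\Big(2\pi n+\frac1{2\pi}\sum_{k=1}^n b_k^2\Big).
\]
\end{lem}

\begin{proof}
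Attach to the $k$-th boundary component a round hemisphere whose equator has length $b_k$. The result is a torus $\widehat T$ of area $2\pi n+\sum b_k^2/(2\pi)$. Loewner's inequality \cite{Pu} says that a shortest non-contractible loop on a Riemannian torus has squared length at most $2/\sqrt3$ times the area. It applies to $\widehat T$ by uniform approximation with smooth metrics.

Such a loop meets each open hemisphere in half great circles. Replace each of these by half of the equator, which changes neither the length nor the homotopy class. We obtain a loop in $T$ that satisfies the bound and is non-contractible in $\widehat T$.

Now take a shortest closed geodesic of $T$ that is non-contractible in $\widehat T$. It is simple, for otherwise it would split into two shorter loops, one of which is non-contractible in $\widehat T$. A simple non-contractible curve on a torus is non-separating.
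\end{proof}

We shall use the following cases of the lemma:
\begin{equation}\label{eq:cases}
\begin{array}{ll}
\ell<4.9&\text{if $n\le2$ and all $b_k\le5.05$},\\
\ell<6&\text{if $n=3$ and all $b_k\le5.05$},\\
\ell<6.8&\text{if $n=4$, $b_1,b_2\le4.6$ and $b_3,b_4\le5.05$}.
\end{array}
\end{equation}
Indeed, the bounds on $\ell^2$ in these cases are less than $23.9$, $35.9$ and $46.18$ respectively, and $6.8^2=46.24$.

\begin{lem}\label{lem:genus2}
Let $S$ be a compact hyperbolic surface of genus two with one or two geodesic boundary components, each of length at most $5.05$. Then the interior of $S$ contains a simple closed geodesic of length at most $5.05$.
\end{lem}

\begin{proof}
Suppose not, and put $r=2.525$. By a theorem of Parlier \cite{Pa}, the boundary lengths of a hyperbolic surface can be increased by any prescribed amounts without decreasing the length of any interior simple closed geodesic. We may therefore assume that every boundary component has length exactly $2r$. A shortest closed geodesic of $S$ is simple, so every non-contractible loop now has length at least $2r$. Hence distinct geodesic segments of length less than $r$ that start at the same point have distinct endpoints.

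Let $V$ be the area of $S$ and $B$ its total boundary length. For a unit tangent vector $v$, let $\tau(v)\in[0,\infty]$ be the time at which its geodesic leaves $S$. Polar coordinates at a point $p$ give
\[
V\ge\int_0^r\big|\{v\in T_p^1S:\tau(v)>t\}\big|\,\sinh t\,dt ,
\]
where $|\cdot|$ is angle measure. We integrate this over $p$.

The Liouville measure has total mass $2\pi V$. Parametrize the vectors with $\tau<\infty$ by their exit point $s$, exit angle $\varphi\in(-\pi/2,\pi/2)$ and exit time $\tau$. By Santal\'o's formula \cite{Sa}, the measure is $\cos\varphi\,ds\,d\varphi\,d\tau$ in these coordinates. So the set $\{\tau\le t\}$ has measure at most $2Bt$, and
\[
V^2\ge\int_0^r(2\pi V-2Bt)\sinh t\,dt .
\]
Equivalently,
\begin{equation}\label{eq:average}
\frac V{2\pi}\ge\cosh r-1-\frac{B}{\pi V}\,(r\cosh r-\sinh r).
\end{equation}
The pair $(V,B)$ is $(6\pi,5.05)$ or $(8\pi,10.1)$. In both cases $V/(2\pi)\le4$ and $B/(\pi V)<0.128$. Moreover, $\cosh r>6.285$ and $r\cosh r-\sinh r<9.67$. The right side of \eqref{eq:average} therefore exceeds $4.04$, which is a contradiction.
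\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We begin with a statement about bordered surfaces.

\smallskip
\noindent{\bf Claim.} Let $S$ be a compact hyperbolic surface of genus two whose boundary is either one geodesic of length at most $5.05$, or two geodesics of length at most $4.6$. Then the interior of $S$ contains two disjoint simple closed geodesics with connected complement, of lengths at most $5.05$ and $6.8$ respectively.
\smallskip

Let $\delta$ be the geodesic given by Lemma \ref{lem:genus2}. There are three possibilities.

If $\delta$ is non-separating, cutting along it gives a surface of genus one to which the second or third line of \eqref{eq:cases} applies. We take $\delta$ and the geodesic so obtained.

If $\delta$ separates $S$ into two pieces of genus one, then one piece has at most two boundary components and the other has at most three. We apply \eqref{eq:cases} to each piece.

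Otherwise $\delta$ cuts off a planar piece. This can happen only when $S$ has two boundary components, and the other piece then has genus two and boundary $\delta$. We apply to that piece the case of one boundary component, which is already complete. This proves the claim.

\smallskip
Now let $R$ be closed of genus $g\in\{2,3\}$, and let $\gamma$ be a shortest closed geodesic. It is simple. An open disc of radius $\ell(\gamma)/2$ embeds in $R$, so
\[
2\pi\big(\cosh(\ell(\gamma)/2)-1\big)\le4\pi(g-1)\le8\pi .
\]
Thus $\ell(\gamma)\le2\arcosh5<4.6$.

Suppose $g=2$. If $\gamma$ is non-separating, we take $\gamma$ and apply the first line of \eqref{eq:cases} to its complement. If $\gamma$ is separating, we apply that line to both pieces.

Suppose $g=3$. If $\gamma$ is non-separating, we take $\gamma$ and apply the claim to its complement. If $\gamma$ is separating, we apply the first line of \eqref{eq:cases} to the piece of genus one and the claim to the piece of genus two.

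In every case we obtain a cut system satisfying (b), and Theorem \ref{thm:criterion} completes the proof.
\end{proof}

\section{Classical Schottky uniformization III: Infinite genus}\label{sec:infinite}

We recall the definition from \cite{BM}. Let $\mathcal C=\{C_i,C_i'\}_{i\in\mathbb N}$ be circles bounding disjoint closed discs, such that no point of one circle is a limit of points of the others. Let $G$ be generated by M\"obius transformations taking the exterior of $C_i$ onto the interior of $C_i'$. Then $G$ is a \emph{classical Schottky group} if the interior of the common exterior of $\mathcal C$ is a fundamental domain and the limit set is totally disconnected.

\begin{thm}\label{thm:infinite}
Let $R$ be a Riemann surface of infinite genus with no planar ends. Suppose $R$ is a union of geodesic pairs of pants with cuffs of length at most $3$. Then $R$ is uniformized by a classical Schottky group.
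\end{thm}

\begin{proof}
Choose a maximal tree in the dual graph of the pants decomposition, and let $\gamma_1,\gamma_2,\dots$ be the cuffs that are not edges of this tree. The universal cover of the graph determines a regular covering $\Omega\to R$ with free deck group $G$. The surface $\Omega$ is a tree of pairs of pants. It is planar, so by Koebe's uniformization theorem for planar surfaces we may regard it as a domain in $\Chat$. Put $\Lambda=\Chat\setminus\Omega$.

The standard collar about a cuff contains, in the coordinate \eqref{eq:collar}, the annulus $A(0.91)$, because
\[
\tfrac{2\pi}3\arctan(1/\sinh1.5)>0.91 .
\]
Fix a base pair of pants in $\Omega$. The collars about the lifted cuffs at combinatorial distance $n$ from it form finitely many disjoint annuli that together separate it from $\Lambda$. The annuli of level $n+1$ are nested inside those of level $n$, and all the moduli are bounded below. By the nested annuli criterion \cite[\S2.8]{Mc}, the set $\Lambda$ is totally disconnected and has absolute area zero. Every conformal embedding of the complement of such a set into $\Chat$ is a M\"obius transformation \cite{AB}. Thus $G$ consists of M\"obius transformations.

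By Corollary \ref{cor:table}, a lift of the collar about each $\gamma_i$ contains an essential circle. As in Lemma \ref{lem:classical}, the translates of these circles divide $\Omega$ into translates of a domain $D$. The boundary of $D$ in $\Omega$ is a family of circles $\mathcal C=\{C_i,C_i'\}$ paired by free generators of $G$. These circles lie in disjoint collars, so none contains a limit point of the others.

Each point of $\Lambda$ has arbitrarily small disc neighborhoods bounded by lifted cuffs. Each such disc contains a lift of some $\gamma_i$ in its interior, since otherwise $R$ would have a planar end. It therefore contains a translate of $D$ other than $D$ itself. It follows that $\Lambda$ is the limit set of $G$, so $\Omega=\Omega(G)$. It also follows that no point of $\Lambda$ is interior to the common exterior of $\mathcal C$, so that interior is exactly $D$. Hence $G$ is a classical Schottky group, and $\Omega(G)/G=R$.
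\end{proof}

\end{document}
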